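\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newenvironment{quoted}[1]{\medskip\noindent{\bf #1.}\itshape}{\medskip}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nef}{\operatorname{Nef}}

\title{Rational curves on Calabi-Yau threefolds\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth projective threefold in characteristic $p>0$ with numerically trivial canonical class and Picard number at least two contains a rational curve, unless its tangent bundle is numerically flat. The prime $p$ is arbitrary and no lifting is assumed. For Picard number two we also show that a boundary ray of the nef cone is rational if $c_2$ is positive on it.
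\end{abstract}

\section{Introduction}

Throughout, the ground field is algebraically closed of characteristic $p>0$. By a Calabi-Yau threefold we mean a smooth connected projective threefold $X$ with $K_X\equiv0$. A rational curve is an integral curve with normalization $\mathbb P^1$.

It is an old problem whether every Calabi-Yau threefold, apart from the flat ones, contains a rational curve. For simply connected complex threefolds, Wilson \cite{wi1} proved this for Picard number $\rho(X)>19$, and Heath-Brown and Wilson \cite{hw} for $\rho(X)>13$. Peternell \cite{pe} and Oguiso \cite{og1} obtained rational curves from non-ample effective divisors and from fibrations. Diverio and Ferretti \cite{df} treated $\rho(X)>4$ when there is a non-trivial nef line bundle which is not ample. The recent report \cite{js} also refers to a proposed proof, by Li, of the cone conjecture in dimension three.

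The classical arguments use vanishing theorems, generic smoothness and the log minimal model program. The first two fail in characteristic $p$. Nor can one reduce to the complex case, since Calabi-Yau threefolds need not lift \cite{hi,sc}. To our knowledge, no lower bound on $\rho(X)$ was known to force a rational curve in positive characteristic. We show that two is enough.

\begin{quoted}{Theorem \ref{main}}
Let $X$ be a Calabi-Yau threefold with $\rho(X)\ge2$. Then $X$ contains a rational curve, or $T_X$ is numerically flat.
\end{quoted}

Here numerically flat means that the bundle and its dual are nef. This alternative cannot be omitted (Example \ref{igusa}), but each of the following conditions excludes it.

\begin{quoted}{Corollary \ref{maincor}}
A Calabi-Yau threefold $X$ with $\rho(X)\ge2$ contains a rational curve if $c_2(X)\not\equiv0$, or if $c_3(X)\ne0$, or if $\pi_1^{\text{\rm\'et}}(X)=1$ and $H^0(\Omega^1_X)=0$.
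\end{quoted}

Following Wilson, we apply Riemann-Roch to lattice points close to the cubic $\{D^3=0\}$. Wilson looks for such points outside the nef cone, and this requires a large Picard number. We use points inside it. If there is no rational curve and $c_2(X)\not\equiv0$, continued fractions give ample line bundles $L$ for which $c_2(X).L$ is large and at least a fixed multiple of $L^3$. Then $h^0(L)$ exceeds $L^3/6$ by a fixed factor, and this has a geometric consequence.

\begin{quoted}{Theorem \ref{excess}}
For every $\delta>0$ there are integers $b,h_0$ with the following property. Let $L$ be an ample line bundle on a Calabi-Yau threefold $X$, such that every member of $|L|$ is a prime divisor and
$$h^0(L)\ge\max\{h_0,\ (1+\delta)L^3/6\}.$$
Then there are an integral curve $Z$ with $L.Z\le b$, moving in a family which covers $X$, and two distinct prime divisors which meet each other and are disjoint from $Z$.
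\end{quoted}

In characteristic zero, the principle that small Seshadri constants come from fibrations is due to Nakamaye \cite{na} and Hwang and Keum \cite{hk}. It rests on the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{ekl}, which we replace by an argument with the trace of Frobenius.

Theorem \ref{excess} also applies when rational curves are present. Wilson \cite{wi2} conjectured that the nef cone is rational polyhedral if $c_2$ is strictly positive on it; see \cite{og2,lp} for complex threefolds with $\rho=2$. In the last section we obtain the case $\rho=2$ in characteristic $p$.

\begin{quoted}{Theorem \ref{two}}
Let $X$ be a Calabi-Yau threefold with $\rho(X)=2$. Every boundary ray of $\Nef(X)$ on which $c_2(X)$ is positive is rational. If $X$ is not uniruled and $c_2(X)\not\equiv0$, both boundary rays are rational.
\end{quoted}

Our method says nothing about rational curves when $\rho(X)=1$.

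\section{Notation and quoted results}

The letter $X$ is reserved for a Calabi-Yau threefold. Line bundles are written additively.

\begin{center}
\begin{tabular}{|l|l|}
\hline
$H$ & a fixed very ample line bundle on $X$\\
$\Lambda$, $N^1(X)$ & the lattice $\operatorname{Pic}(X)/\!\equiv$ and the space $\Lambda\otimes\mathbb R$\\
$\Nef(X)$ & the nef cone in $N^1(X)$\\
$c_2$ & the linear form $D\mapsto c_2(X).D$ on $N^1(X)$\\
$\varepsilon(L,x)$ & the Seshadri constant $\inf_{C\ni x}L.C/\mult_xC$\\
$F$, $q$ & the absolute Frobenius and a power $q=p^e$\\
$J^{[q]}$ & the ideal generated by the $q$-th powers of elements of $J$\\
\hline
\end{tabular}
\end{center}

Since $K_X\equiv0$, Riemann-Roch reads
\begin{equation}\label{rr}
\chi(L)=\tfrac16L^3+\tfrac1{12}c_2.L.
\end{equation}
For a prime divisor $S\subset X$, let $\nu:\bar S\to S$ be the normalization, $Y\to\bar S$ the minimal resolution and $\tau:Y\to S$ their composite. Then
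\begin{equation}\label{adj}
\tau^*S\equiv\tau^*K_S=K_Y+\Delta,
\end{equation}
where $\Delta$ is effective and pushes forward to the conductor divisor on $\bar S$.

We use the following results.
\begin{enumerate}
\item[(F1)] \emph{Hodge index theorem.} The form $(D,D')\mapsto D.D'.H$ on $N^1(X)$ has signature $(1,\rho(X)-1)$.

\item[(F2)] The augmented base locus ${\bf B}_+(D)$ of a nef $\mathbb R$-divisor $D$ is the union of the positive-dimensional subvarieties $V$ with $D^{\dim V}.V=0$ \cite{bi}. Recall that ${\bf B}_+(D)$ is the stable base locus of $D-A$ for $A$ ample and sufficiently small. It is empty only if $D$ is ample.

\item[(F3)] If $X$ is not uniruled, $T_X$ is strongly slope semistable for every polarization \cite{la3}. (The hypothesis $p\ge(n-1)(n-2)$ made there is void for $n=3$.) Hence $c_2\ge0$ on $\Nef(X)$, by Bogomolov's inequality for strongly semistable sheaves \cite{la1}. If moreover $c_2.H=0$, then $T_X$ is numerically flat. Numerically flat bundles have numerically trivial Chern classes. For the last two statements see \cite{la2}.

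\item[(F4)] The slope $H$-semistable rank two bundles $V$ on $X$ with fixed determinant and $c_2(V).H\le0$ form a bounded family \cite[Thm 4.4]{la1}.

\item[(F5)] The trace $\Tr:F^e_*\omega_X\to\omega_X$ has the following local property. For a function $f$ and an ideal $J$, one has $f\in J^{[q]}$ if and only if $\Tr(fg)\in J\omega_X$ for all local sections $g$ of $\omega_X$. This is duality for the finite flat morphism $F^e$.
\end{enumerate}

\section{Linear systems on Calabi-Yau threefolds}

In this section $X$ may contain rational curves.

\subsection{Counting sections}

The lower bound uses the standard Frobenius argument for $H^1$; compare \cite[II.6]{ko}.

\begin{lemma}\label{lower}
Outside a finite set of numerical classes, every ample line bundle $L$ satisfies $h^0(L)\ge\frac16L^3+\frac1{12}c_2.L$.
\end{lemma}

\begin{proof}
By (\ref{rr}) it suffices to show $H^2(L)=0$, that is $H^1(-N)=0$ for $N=L-K_X$. Suppose $H^1(-N)\ne0$. Since $H^1(-qN)=0$ for $q\gg0$, the Frobenius map $H^1(-qN)\to H^1(-pqN)$ has a kernel for some $q\ge1$. So $(F_*\cO_X/\cO_X)(-qN)$ has a non-zero section. The differential embeds $F_*\cO_X/\cO_X$ in $F_*\Omega^1_X$, and we obtain $\cO_X(pqN)\subset\Omega^1_X$. The degrees of invertible subsheaves of $\Omega^1_X$ are bounded above. This bounds $L.H^2$ and leaves finitely many ample classes.
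\end{proof}

The upper bound uses Newton-Okounkov bodies \cite{kk,lm}. Their relation to Seshadri constants is studied in \cite{kl}.

\begin{lemma}\label{upper}
For every ample line bundle $L$ and every $x\in X$,
$$h^0(L)\le\Big(1+\frac3{\varepsilon(L,x)}\Big)^3\,\frac{L^3}6.$$
\end{lemma}

\begin{proof}
Choose local parameters and a local frame of $L$ at $x$. Order $\mathbb N^3$ by total degree and then lexicographically. Let $\Gamma_m\subset\mathbb N^3$ be the set of smallest exponents of the Taylor series of non-zero sections of $mL$. It has $h^0(mL)$ elements. By \cite[Prop.\ 2.1]{lm}, the closed convex hull $Q$ of $\bigcup_m\frac1m\Gamma_m$ has volume $L^3/6$.

Write $\varepsilon=\varepsilon(L,x)$ and let $0<t<\varepsilon$ be rational. On the blow-up of $x$, with exceptional divisor $E$, the class $L-tE$ is ample. By Serre vanishing, $H^0(mL)\to\cO_X/\fm_x^{mt}$ is onto for $m$ large and divisible. So $\Gamma_m$ contains all exponents of degree less than $mt$. Hence $Q$ contains $\varepsilon$ times the standard simplex, and $[0,1)^3\subset\frac3\varepsilon Q$. The unit cubes $a+[0,1)^3$ with $a\in\Gamma_1$ are disjoint and lie in $(1+\frac3\varepsilon)Q$. Comparing volumes gives the claim.
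\end{proof}

\subsection{Two applications of the trace map}

The first lemma is a form of Schwede's $F$-adjunction \cite{sw}. We prove the case that we need.

\begin{lemma}\label{basecurve}
Let $M$ be a line bundle, and let the curve $Z$ be an irreducible component of the base locus of $|M|$. If $M.Z<0$, then $Z$ is rational.
\end{lemma}

\begin{proof}
Let $\fn$ be the maximal ideal of $\cO_{X,Z}$ and $\fb\subset\fn$ the base ideal of $|M|$. Choose $c$ with $\fn^c\subset\fb$, and an ample $A$ with ${\mathcal I}_Z(A)$ globally generated. Given $q$, let $j$ be maximal with $\fb^j\not\subset\fn^{[q]}$. Then let $i$ be maximal with $\fb^j\fn^i\not\subset\fn^{[q]}$. We have $j\ge\lfloor(q-1)/c\rfloor$ and $i<c$. The ideal $\fb^j\fn^i$ is generated by global sections of $jM+iA$, so one of these sections satisfies
$$s\notin\fn^{[q]},\qquad s\,\fn\subset\fn^{[q]}.$$

Put ${\mathcal G}=\cO_X((1-q)K_X-jM-iA)$. By (F5), the map $\Tr(s\,\cdot):F^e_*{\mathcal G}\to\cO_X$ sends $F^e_*({\mathcal I}_Z{\mathcal G})$ into ${\mathcal I}_Z$, and the induced map $F^e_*({\mathcal G}|_Z)\to\cO_Z$ is non-zero. Let $\tilde Z$ be the normalization of $Z$, with genus $g$ and conductor divisor $C$. Restricting our map to the subsheaf ${\mathcal G}|_{\tilde Z}(-C)$ of ${\mathcal G}|_Z$ gives a non-zero map
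$$F^e_*({\mathcal G}|_{\tilde Z}(-C))\longrightarrow\cO_{\tilde Z}.$$
It is $\cO_{\tilde Z}$-linear, because it is so at the generic point. Duality on $\tilde Z$ now yields
$$(1-q)(2g-2)+j\,M.Z+i\,A.Z+\deg C\ge0.$$
For $q\to\infty$ we have $j\to\infty$, while $i$ is bounded. Thus $g=0$.
\end{proof}

The second lemma says that a high multiplicity at one point spreads along curves of small degree. For an ample $L$, let $U(L)$ be the set of points $y$ outside the base locus of $|L|$ such that $4L-3E$ is ample on the blow-up of $y$. This set is open.

\begin{lemma}\label{spread}
Let $Z$ be an integral curve, $x\in Z$ and $y\in Z\cap U(L)$. Let $s\in H^0(L)$ satisfy $\mult_ys\le m$, where $m\ge1$. Then
$$\mult_xs\le m\,(5L.Z+3).$$
\end{lemma}

\begin{proof}
Choose $s_0\in H^0(L)$ with $s_0(y)\ne0$. Put $j=\lfloor(q-1)/m\rfloor$ and $f=s^js_0^{q-j}\in H^0(qL)$. Since $\mult_yf<q$, we have $f\notin\fm_y^{[q]}$. By (F5) there is a local section $g$ of $K_X+4qL$ such that $\Tr(fg)$ does not vanish at $y$. This property depends only on $g$ modulo $\fm_y^{3q}\subset\fm_y^{[q]}$. For $q\gg0$, Serre vanishing for $4L-3E$ therefore allows us to take $g$ global.

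The section $\sigma=\Tr(fg)\in H^0(K_X+5L)$ does not vanish identically on $Z$. Hence $\sigma\notin\fm_x^a$ for $a=5L.Z+1$. Inspecting monomials in three variables shows $\fm_x^{(a+2)q}\subset(\fm_x^a)^{[q]}$. By (F5) we get $f\notin\fm_x^{(a+2)q}$, so $j\mult_xs<(a+2)q$. Now let $q\to\infty$.
\end{proof}

\subsection{Line bundles with many sections}

\begin{thm}\label{excess}
For every $\delta>0$ there are integers $b,h_0$ with the following property. Let $L$ be an ample line bundle on a Calabi-Yau threefold $X$, such that every member of $|L|$ is a prime divisor and
$$h^0(L)\ge\max\{h_0,\ (1+\delta)L^3/6\}.$$
Then there are an integral curve $Z$ with $L.Z\le b$, moving in a family which covers $X$, and two distinct prime divisors which meet each other and are disjoint from $Z$.
\end{thm}

\begin{proof}
Choose a positive integer $B$ with $(1+3/B)^3<1+\delta$, and set
$$\beta=\binom{B+2}3,\quad b=12\beta,\quad r=b(5b+3)+1,\quad h_0=\binom{r+2}3+2.$$
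Write $h=h^0(L)$. Call an integral curve \emph{small} if its $L$-degree is at most $b$. By hypothesis, any two distinct members of $|L|$ meet in a curve of $L$-degree $L^3$.

\emph{Step 1. Small curves cover a dense open subset of $X$.}
By Lemma \ref{upper}, $\varepsilon(L,x)<B$ for all $x$. Choose an integral curve $Z_x\ni x$ with $L.Z_x<B\mult_xZ_x$. Multiplicity at least $B$ at $x$ imposes at most $\beta$ conditions on a section of $L$, and forces it to vanish on $Z_x$. Let $n=\lfloor(h-2)/\beta\rfloor$, so that $n\ge h/(2\beta)$. Any $n$ of the curves $Z_x$ lie in two distinct members of $|L|$. If they were distinct and none of them small, we would get $L^3>nb\ge6h>L^3$. So only finitely many of the curves $Z_x$ are not small.

\emph{Step 2. The set $U(L)$ is not empty.}
Let $\phi$ be the morphism defined by $|L|$ outside its base locus. Its image is not a curve: otherwise a hyperplane through two points of the image would give a reducible member of $|L|$. So $\phi$ has a non-empty fibre of dimension at most one. Let $y$ be a smooth point of this fibre, taken with its reduced structure, and let $C\ni y$ be an integral curve. If $\phi$ contracts $C$, then $\mult_yC=1$. If not, some member of $|L|$ passes through $y$ and does not contain $C$. In both cases $L.C\ge\mult_yC$. So $\varepsilon(L,y)\ge1$ and $y\in U(L)$.

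\emph{Step 3. A small curve $Z$ which meets $U(L)$ meets only finitely many small curves.}
Fix $x\in Z$. As $h\ge h_0$, two distinct members of $|L|$ have multiplicity at least $r$ at $x$. By Lemma \ref{spread} their multiplicity exceeds $b$ at all points of $Z\cap U(L)$, and by semicontinuity at all points of $Z$. So both members contain every small curve which meets $Z$.

\emph{Step 4. Construction of the divisors.}
Small curves form a bounded family. By Steps 1 and 2 there is an integral projective subvariety $T$ of the Hilbert scheme, with universal family $\pi:{\mathcal Z}\to T$, such that $g:{\mathcal Z}\to X$ is surjective and a dense open set $T_0\subset T$ parametrizes small curves which meet $U(L)$. By Step 3, $g$ is quasi-finite on $\pi^{-1}(T_0)$. In particular $\dim T=2$.

The set $\Sigma\subset X$ over which $g$ has infinite fibres is closed of dimension at most one. So $g^{-1}(\Sigma)\cap\pi^{-1}(T_0)$ has dimension at most one, and a general member $Z$ of the family misses $\Sigma$. A general $Z$ also meets the proper closed set $g(\pi^{-1}(T\setminus T_0))$ in only finitely many points. Hence only finitely many members parametrized by $T\setminus T_0$ meet $Z$. Together with Step 3, this shows that $T_Z=\pi(g^{-1}(Z))$ is finite.

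Fix $t\in T_0\setminus T_Z$. For an integral curve $A\subset T$ which passes through $t$ and misses $T_Z$, the set $S=g(\pi^{-1}(A))$ is a prime divisor. It contains $Z_t$ and is disjoint from $Z$. Choose a second such curve $A'$, not contained in the proper closed set $\{t':Z_{t'}\subset S\}$. Components of suitable hypersurface sections of $T$ will do for both. Then $S$ and $S'=g(\pi^{-1}(A'))$ are as required.
\end{proof}

The line bundles to which we apply this theorem come from irrational rays.

\begin{lemma}\label{approx}
Let $D=\alpha+tH$ be nef, with $\alpha\in\Lambda$ and $t$ irrational. Assume $D^3=0$ and $c_2.D>0$. Then there is a sequence $L_n=a_nD+e_nH$ in $\Lambda$ such that
\begin{equation}\label{seq}
a_n\to\infty,\qquad e_n>0,\qquad a_ne_n\ \text{is bounded}.
\end{equation}
For any sequence in $\Lambda$ satisfying $(\ref{seq})$ we have $c_2.L_n\to\infty$, and there is $\theta>0$ such that $L_n$ is ample and $L_n^3\le\theta\,c_2.L_n$ for $n\gg0$.
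\end{lemma}

\begin{proof}
Every second convergent $u/v$ of $t$ satisfies $0<u-vt<1/v$. Take the classes $v\alpha+uH=vD+(u-vt)H$. The second claim follows from
$$L_n^3=3a_n^2e_nD^2.H+3a_ne_n^2D.H^2+e_n^3H^3=O(a_n)$$
and $c_2.L_n=a_n\,c_2.D+o(1)$.
\end{proof}

\section{Calabi-Yau threefolds without rational curves}

We abbreviate the standing assumption of this section as follows.

\medskip
\begin{tabular}{ll}
$(N)$ & $X$ is a Calabi-Yau threefold which contains no rational curve.
\end{tabular}
\medskip

In situation $(N)$, (F3) gives $c_2\ge0$ on $\Nef(X)$. Moreover, let $S$ be a prime divisor and $Y$ as in (\ref{adj}). Every rational curve on $Y$ is exceptional over $\bar S$. So $Y$ is not ruled and has no $(-1)$-curve. Therefore
\begin{equation}\label{Y}
\begin{array}{l}
K_Y\text{ is nef, and }G^2<0\text{ for every non-zero divisor }G\text{ on }Y\\
\text{whose components are all rational.}
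\end{array}
\end{equation}

\subsection{The nef cone}

\begin{lemma}\label{cone}
In situation $(N)$, every $D\in\partial\Nef(X)$ satisfies $D^3=0$, and every effective divisor is nef.
\end{lemma}

\begin{proof}
Let $D$ be nef with $D^3>0$, and let $S$ be a prime divisor. Write $D\equiv A+aS+G$, where $A$ is ample, $a\ge0$, and $G$ is effective and does not contain $S$. For nef $N$, (\ref{adj}) and (\ref{Y}) give $N.S^2\ge0$, hence $N.D.S\ge N.A.S$. Taking first $N=D$ and then $N=A$, we find
$$D^2.S\ge D.A.S\ge A^2.S>0.$$
In particular $S$ contains only finitely many curves of $D$-degree zero. By (F2), ${\bf B}_+(D)$ is a finite union of curves $Z$ with $D.Z=0$. It is the base locus of a suitable multiple $M$ of a $\mathbb Q$-divisor $D-A'$, with $A'$ ample. Then $M.Z<0$, so each $Z$ is rational by Lemma \ref{basecurve}. Thus ${\bf B}_+(D)=\emptyset$ and $D$ is ample.

The big cone is convex, contains the ample cone and, as just shown, misses its boundary. So the two cones coincide. Taking closures gives the second claim.
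\end{proof}

\begin{lemma}\label{support}
In situation $(N)$, let $M\in\partial\Nef(X)$ satisfy $M^2.H>0$. If a linear form $\lambda$ is non-negative on $\Nef(X)$ and vanishes at $M$, then it is a multiple of $\alpha\mapsto M^2.\alpha$.
\end{lemma}

\begin{proof}
Let $M^2.\alpha>0$ and put $\alpha_s=(1-s)H+s\alpha$. For small $t>0$ and all $s\in[0,1]$,
$$(M+t\alpha_s)^3=3tM^2.\alpha_s+O(t^2)>0.$$
This segment starts in the ample cone, and by Lemma \ref{cone} it does not reach the boundary. So $M+t\alpha$ is ample and $\lambda(\alpha)\ge0$. Thus $\lambda$ is non-negative on the half-space $\{M^2.\alpha>0\}$.
\end{proof}

\subsection{The second Chern class on rational boundary points}

We show that $c_2$ vanishes at all lattice points of $\partial\Nef(X)$. Over $\mathbb C$, results of this kind are due to Wilson, Peternell and Oguiso \cite{wi1,pe,og1}, and are obtained from fibrations. We work on a single, possibly non-normal, surface instead.

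\begin{lemma}\label{surface}
Let $Y$ be a smooth projective surface with $K_Y$ nef, $K_Y^2=0$ and $\chi(\cO_Y)>0$. Then there is a non-zero effective divisor $G$ with $G^2\ge0$ whose components are all rational.
\end{lemma}

\begin{proof}
By the classification \cite{bm}, $Y$ is a K3 surface or has an elliptic or quasi-elliptic fibration. On a K3 surface every ample linear system contains a sum of rational curves; see \cite{bht,ll} for this theorem of Bogomolov and Mumford in characteristic $p$. For a quasi-elliptic fibration take a general fibre. For an elliptic fibration, multiples of smooth curves contribute nothing to the Euler number $12\chi(\cO_Y)$, even when they are wild \cite[Ch.\ V]{cd}. So there is a fibre of another type, and its components are rational.
\end{proof}

\begin{lemma}\label{prime}
In situation $(N)$, a prime divisor $S$ with $S^3=0$ satisfies $c_2.S=0$.
\end{lemma}

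\begin{proof}
By (\ref{rr}), $c_2.S=12\chi(\cO_S)$. Since $S$ is nef, it suffices to prove $\chi(\cO_S)\le0$.

The divisor $P=K_Y+\Delta$ is nef with $P^2=0$. Hence $P.K_Y=P.\Delta=0$. As $K_Y$ is nef too, $K_Y^2=K_Y.\Delta=0$. By Lemma \ref{surface} and (\ref{Y}) we get $\chi(\cO_Y)\le0$.

Each component $\Gamma$ of $\Delta$ has $P.\Gamma=K_Y.\Gamma=0$, and therefore $\Delta.\Gamma=0$. So $\Delta$ is nef and its connected components have square zero. If one of them were reducible, all its components would have negative square. They would be $(-2)$-curves, contrary to (\ref{Y}). Hence $\Delta=\sum m_i\Gamma_i$ with disjoint curves $\Gamma_i$ of square zero and arithmetic genus one. By (\ref{Y}) they are smooth elliptic curves.

A curve $\Gamma'$ which is exceptional over $\bar S$ has $P.\Gamma'=0$, so $K_Y.\Gamma'=\Delta.\Gamma'=0$. Thus $\bar S$ has only rational double points and $\chi(\cO_{\bar S})=\chi(\cO_Y)\le0$. Also, we may regard $\Delta$ as a divisor in the smooth locus of $\bar S$.

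Let $C\subset S$ be the subscheme defined by the conductor ideal $\nu_*\cO_{\bar S}(-\Delta)$. Then $\cO_C\subset\nu_*\cO_\Delta$, and duality gives
$$0\longrightarrow\nu_*\omega_{\bar S}\longrightarrow\omega_S\longrightarrow\omega_S|_C\longrightarrow0.$$
Since $\omega_S$ has degree zero on the components of $C$, Serre duality yields
$$\chi(\cO_S)=\chi(\cO_{\bar S})+\chi(\cO_C).$$

It remains to see that $\chi(\cO_C)\le0$. Choose two general points $x_j,x_j'$ on each component of $C_{\rm red}$. Lift $\cO(\sum(x_j-x_j'))$ to a line bundle ${\mathcal P}$ on the curve $C$. The curve $\nu(\Gamma_i)$ is not rational, so its normalization is elliptic, and pull-back from its Jacobian to that of $\Gamma_i$ is an isogeny. For general points, the degree zero line bundles
$$\nu^*{\mathcal P}|_{\Gamma_i}\otimes\cO_{\Gamma_i}(-l\Gamma_i),\qquad 0\le l<m_i,$$
are therefore non-trivial. They are the graded pieces of a filtration of $\nu^*{\mathcal P}$ on $\Delta$. Hence $H^0(C,{\mathcal P})\subset H^0(\Delta,\nu^*{\mathcal P})=0$, and $\chi(\cO_C)=\chi({\mathcal P})\le0$.
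\end{proof}

To pass from effective to nef classes we use rank two extensions, as in Mumford's proof of vanishing on surfaces.

\begin{lemma}\label{boundary}
In situation $(N)$, every $M\in\Lambda\cap\partial\Nef(X)$ satisfies $c_2.M=0$.
\end{lemma}

\begin{proof}
Suppose $c_2.M>0$, and represent $M$ by a line bundle. No non-zero effective divisor is numerically proportional to $M$. Indeed, its components would be nef with cube zero, and Lemma \ref{prime} would give $c_2.M=0$. For $m>0$ put $N=2mM-K_X$. By (\ref{rr}),
\begin{equation}\label{grow}
h^1(-N)=h^2(2mM)\ge\tfrac m6\,c_2.M.
\end{equation}
Choose a non-split extension
$$0\longrightarrow\cO_X\longrightarrow V\longrightarrow\cO_X(N)\longrightarrow0.$$

We claim that $V$ is slope $H$-semistable. Otherwise there is a saturated invertible subsheaf $\cO_X(A)$ with $(2A-N).H^2>0$. It maps non-trivially to $\cO_X(N)$, so $N-A\sim G$ with $G$ effective, hence nef. As the extension is not split, $G\ne0$. The induced section of $V(-A)$ vanishes in codimension at least two, so $-A.G.H\ge0$. This means
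$$N.G.H\le G^2.H.$$
It follows that $(N-2G)^2.H\ge0$. Also $(N-2G).H^2>0$. So $N-2G$ lies in the closed positive cone of the form in (F1), as do $N$ and $G$. Therefore $(N-2G).G.H\ge0$, that is
$$N.G.H\ge2G^2.H.$$
The two inequalities force $N.G.H=G^2.H=0$. By (F1), $G$ is then proportional to $M$, which was excluded. This proves the claim.

The bundles $V(-mM)$ have determinant $-K_X$, and
$$c_2(V(-mM)).H=-m^2M^2.H\le0.$$
By (F4), $h^1(V\otimes V^\vee)$ is bounded independently of $m$. Since $h^0(V)=1$, the sequences
$$0\to\cO_X(-N)\to V^\vee\to\cO_X\to0,\qquad 0\to V^\vee\to V\otimes V^\vee\to V\to0$$
give $h^1(-N)\le h^1(V\otimes V^\vee)+2$. This contradicts (\ref{grow}) for large $m$.
\end{proof}

\subsection{The existence of rational curves}

Call a non-zero class in $\Lambda\cap\Nef(X)$ \emph{indecomposable} if it is not a sum of two such classes. The degree $D.H^2$ is a positive integer on these classes, so each of them is a sum of indecomposable ones.

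\begin{lemma}\label{indec}
In situation $(N)$, for every $\theta>0$ there is a constant $c_0>0$ such that every indecomposable ample class $L$ with $L^3\le2\theta\,c_2.L$ satisfies $c_2.L\le c_0$.
\end{lemma}

\begin{proof}
Take $b$ and $h_0$ from Theorem \ref{excess} for $\delta=1/(4\theta)$. We may discard the finitely many exceptions of Lemma \ref{lower}, and we may assume $c_2.L\ge12h_0$. Then $h^0(L)\ge h_0$ and $h^0(L)\ge(1+\delta)L^3/6$. Effective divisors are nef, so all members of $|L|$ are prime. Let $Z$, $S$ and $S'$ be the curve and the divisors of Theorem \ref{excess}.

The class $M=S+S'$ is nef, $M.Z=0$, and $M^2.H\ge2S.S'.H>0$. By Lemma \ref{boundary}, $c_2.M=0$. Lemma \ref{support} applies both to $c_2$ and to the non-zero form $\alpha\mapsto\alpha.Z$. So $c_2$ is a multiple of the latter, and
$$c_2.L=\frac{c_2.H}{H.Z}\,L.Z\le b\,c_2.H.\qedhere$$
\end{proof}

\begin{thm}\label{main}
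Let $X$ be a Calabi-Yau threefold with $\rho(X)\ge2$. Then $X$ contains a rational curve, or $T_X$ is numerically flat.
\end{thm}

\begin{proof}
Assume $(N)$. By (F3) it suffices to exclude $c_2.H>0$, so suppose that this holds. As $\rho(X)\ge2$, there is a non-zero $\alpha\in\Lambda$ with $c_2.\alpha=0$. After a change of sign, $\alpha$ is not nef. Let $t>0$ be minimal such that $D=\alpha+tH$ is nef. Then $c_2.D>0$. By Lemma \ref{cone} we have $D^3=0$, and by Lemma \ref{boundary} the number $t$ is irrational. Lemma \ref{approx} gives $\theta>0$ and ample classes $L\in\Lambda$ with
$$L^3\le\theta\,c_2.L$$
and with $c_2.L$ arbitrarily large.

Write such an $L$ as a sum of indecomposable classes $A_i$. The non-ample summands have $c_2.A_i=0$ by Lemma \ref{boundary}. Since $\sum A_i^3\le L^3$, the summands with $A_i^3>2\theta\,c_2.A_i$ contribute at most $\frac12c_2.L$ to $c_2.L$. Let $n$ be the number of the remaining summands, which are ample. By Lemma \ref{indec},
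$$\tfrac12\,c_2.L\le nc_0.$$
Any product of three ample classes in $\Lambda$ is at least one. Hence
$$n^3\le L^3\le\theta\,c_2.L\le2\theta c_0n.$$
So $n$ is bounded, and with it $c_2.L$. This is a contradiction.
\end{proof}

\begin{cor}\label{maincor}
A Calabi-Yau threefold $X$ with $\rho(X)\ge2$ contains a rational curve if $c_2(X)\not\equiv0$, or if $c_3(X)\ne0$, or if $\pi_1^{\text{\rm\'et}}(X)=1$ and $H^0(\Omega^1_X)=0$.
\end{cor}

\begin{proof}
In the first two cases $T_X$ is not numerically flat, by (F3). Consider the third. An essentially finite bundle becomes \'etale trivializable after a Frobenius pull-back, hence trivial. Since $H^0(\Omega^1_X)=0$, a trivial bundle carries only one connection. By Cartier descent the original bundle is trivial too. So Nori's fundamental group scheme of $X$ is trivial. Esnault and Mehta \cite{em} prove that all numerically flat bundles on $X$ are then trivial. But $T_X$ is not trivial, again because $H^0(\Omega^1_X)=0$.
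\end{proof}

\begin{example}[Igusa's threefold]\label{igusa}
Let $p\ne2$, and let $t_i$ be a point of order two on an elliptic curve $E_i$, for $i=1,2,3$. The involutions
$$(x,y,z)\mapsto(x+t_1,-y,-z),\qquad(x,y,z)\mapsto(-x,y+t_2,-z+t_3)$$
generate a free action of $(\mathbb Z/2)^2$ on $E_1\times E_2\times E_3$. The quotient $X$ has $\omega_X=\cO_X$, $H^1(\cO_X)=0$ and $\rho(X)=3$. Every morphism $\mathbb P^1\to X$ lifts to the abelian cover and is constant. So the flat case of Theorem \ref{main} does occur.
\end{example}

\section{The nef cone for Picard number two}

We now drop the assumption $(N)$.

\begin{thm}\label{two}
Let $X$ be a Calabi-Yau threefold with $\rho(X)=2$. Every boundary ray of $\Nef(X)$ on which $c_2(X)$ is positive is rational. If $X$ is not uniruled and $c_2(X)\not\equiv0$, both boundary rays are rational.
\end{thm}

\begin{proof}
The second claim follows from the first and (F3), because the kernel of $c_2$ is a rational line. For the first, suppose that $D$ spans an irrational boundary ray and $c_2.D>0$. Then $D.C>0$ for every curve $C$. After scaling, $D=\alpha+tH$ with $\alpha\in\Lambda$ and $t$ irrational.

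Assume first $D^3>0$. By (F2) there is a prime divisor $S$ with $D^2.S=0$. Write $D\equiv A+aS+G$ as in the proof of Lemma \ref{cone}. Then $0\ge D.A.S+aD.S^2$ and $D.A.S>0$, so $D.S^2<0$. By (\ref{adj}), the nef class $\tau^*D$ on $Y$ satisfies $K_Y.\tau^*D<0$. By the cone theorem for surfaces, $\tau^*D-cC$ is pseudoeffective for some $c>0$ and some curve $C$ with $K_Y.C<0$. Since $(\tau^*D)^2=0$, we get $\tau^*D.C=0$. The minimal resolution contracts no $K_Y$-negative curve. So $\tau(C)$ is a curve of $D$-degree zero, a contradiction.

Hence $D^3=0$, and $D$ also spans a boundary ray of the pseudoeffective cone. Thus every non-zero pseudoeffective class $aD+eH\in\Lambda$ has $e>0$. Take $L_n=a_nD+e_nH$ from Lemma \ref{approx}. In the semigroup of non-zero pseudoeffective classes in $\Lambda$, choose a summand $L_n'=a_n'D+e_n'H$ of $L_n$ which cannot be decomposed further. Then
$$0<e_n'\le e_n,\qquad L_n'.H^2\le L_n.H^2.$$
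Since $e_n'\to0$, the classes $L_n'$ leave every finite set, so $a_n'\to\infty$. Also $a_n'\le a_n+O(1)$. Therefore $(L_n')$ satisfies (\ref{seq}). By construction all members of $|L_n'|$ are prime.

By Lemmas \ref{approx} and \ref{lower}, Theorem \ref{excess} applies to $L_n'$ for $n\gg0$, with $\delta$ independent of $n$. It gives curves $Z_n$ with $L_n'.Z_n\le b$. Each $Z_n$ is non-negative on the pseudoeffective cone and vanishes on a prime divisor. As $D.Z_n>0$, it vanishes on the other boundary ray of that cone. So the classes of the $Z_n$ are proportional, and $\kappa=D.Z_n/H.Z_n>0$ does not depend on $n$. Now
$$b\ge L_n'.Z_n\ge a_n'\,D.Z_n\ge a_n'\kappa,$$
which is impossible for large $n$.
\end{proof}

\end{document}
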